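\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\pair}[2]{\left\langle #1,#2\right\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Lipschitz isomorphisms and nontrivial type]{The Lipschitz isomorphism problem for Banach spaces of nontrivial type}
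\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\varepsilon\in(0,1)$ there is a Banach space $Z$ of type $2-\varepsilon$ and cotype $2+\varepsilon$, with separable dual, which contains no isomorphic copy of $\ell_2$ and is Lipschitz isomorphic to $Z\oplus\ell_2$. The separable Lipschitz isomorphism problem therefore has a negative answer even for spaces whose type and cotype are arbitrarily close to those of a Hilbert space. In particular, a bi-Lipschitz embedding of $\ell_2$ into such a space need not give rise to a linear one. By Kwapie\'n's theorem one cannot take $\varepsilon=0$. The space $Z$ is obtained by interpolating between a quotient of a Lipschitz-free space and a two-parameter version of the nonreflexive spaces of Pisier and Xu.
\end{abstract}
\maketitle

\section{Introduction and main results}

Whether Lipschitz isomorphic separable Banach spaces must be linearly isomorphic was for decades a central question of nonlinear Banach space theory; see \cite[Chapter~7]{BL} and \cite{GLZ}. A counterexample was recently given in \cite{OAI1}. It was followed by a space which absorbs $c_0$ in the Lipschitz sense without containing it \cite{OAI2}, and by Tanaka's nonisomorphic spaces at Lipschitz distance one \cite{Tanaka}. In each of these three pairs at least one space contains $c_0$. By Ribe's theorem \cite{Ribe}, none of the six spaces has finite cotype.

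Most positive results rest on differentiation, as in the work of Heinrich and Mankiewicz \cite{HM}. For instance, a separable space which embeds bi-Lipschitzly into a space with the Radon--Nikod\'ym property embeds into it linearly. Attempts to get more out of the method by passing through biduals meet serious obstacles. C\'uth and Kalenda \cite{CK} proved that the Lipschitz-free space over a separable Banach space $X$ is complemented in its bidual only when $X$ is isomorphic to a Hilbert space, which rules out an approach proposed in \cite{GLZ}.

One may instead look for help in local geometry, which Lipschitz isomorphisms are known to preserve. Superreflexivity implies the Radon--Nikod\'ym property, so two Lipschitz isomorphic separable superreflexive spaces embed linearly into each other. The next standard local condition is nontrivial type, also known as $B$-convexity or $K$-convexity. It excludes both $c_0$ and $\ell_1$, and even the existence of a nonreflexive space satisfying it is a difficult theorem of James; see \cite{James}. Our main result says that this condition does not suffice, however close the type and cotype are to $2$.

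\begin{thmx}\label{thm:A}
Let $1<p<\infty$, $1\le p_1<\min\{p,2\}$, $\max\{p,2\}<p_2<\infty$ and $\varepsilon>0$. There is a Banach space $Z$ with the following properties.
\begin{enumerate}[$(a)$]
\item $Z^*$ is separable, and $Z$ has type $p_1$ and cotype $p_2$.
\item Every infinite-dimensional closed subspace of $Z$ contains an isomorphic copy of $\ell_p$.
\item There is a bijection $\Phi:Z\oplus_2\ell_2\to Z$ such that $\Phi$ and $\Phi^{-1}$ are $(1+\varepsilon)$-Lipschitz.
\end{enumerate}
\end{thmx}

If $p\ne2$, then $Z$ contains no copy of $\ell_2$, so $Z\oplus\ell_2$ is not isomorphic to any subspace of $Z$. Choosing $p$ close to $2$ gives the statement in the abstract. A space of type $2$ and cotype $2$ is isomorphic to a Hilbert space \cite{Kwapien}, so the two exponents cannot both be improved to $2$. We know of no earlier counterexample of nontrivial type, either to the separable isomorphism problem or to the linearization of bi-Lipschitz embeddings of separable spaces.

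The general plan is taken from \cite{OAI1}. One first absorbs $\ell_2$ into a Hilbert space $U$ by a bi-Lipschitz bijection $h(u,v)=u+q(u,v)$. One then lifts the displacement $q$ through an operator $Q:Z\to U$. In \cite{OAI1} the lifting space comes from a Lipschitz-free space, and $Q$ is controlled by the compact reduction theorem for weakly null sequences in free spaces; see the account in \cite{Tanaka}. Infinite-dimensional free spaces contain $\ell_1$, so we need a much weaker norm which still prevents linear liftings. Finding such a norm is the main work of this paper.

To state the two ingredients, put $k^+=\max\{k,0\}$, let $\Z^0$ be a singleton, and set
\[
 \Sigma=\{(k,c):k\in\Z,\ c\in\Z^{k^+}\},\qquad I=\N\times\Sigma,\qquad U=\ell_2(I).
\]
For $i=(j,k,c)\in I$ we call $j(i)=j$ the \emph{position} and $k(i)=k$ the \emph{level} of $i$. Fix an enumeration $I=\{i_1,i_2,\dots\}$.

Let $M$ be a Banach space and let $q=(q_i)_{i\in I}:M\to U$ be a Lipschitz map with $q(0)=0$. We call $q$ \emph{localized} if there are a strictly decreasing sequence $(\rho_k)_{k\in\Z}$ of positive numbers and a Lipschitz map $m=(m_j)_{j\in\N}:M\to\ell_2$ such that, with
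\[
 \tau_j(x)=\Big(\sum_{l\ge j}m_l(x)^2\Big)^{1/2},
\]
the following conditions hold for all $x\in M$.
\begin{enumerate}[(L1)]
\item $\sum_{j(i)=j}q_i(x)^2\le 2m_j(x)^2$ for every $j\in\N$.
\item If $i=(j,k,c)$ and $q_i(x)\neq0$, then $\rho_{k+1}<\tau_j(x)<\rho_{k-1}$.
\item If $i=(j,k,c)$ and $q_i(x)\neq0$, then $|kq_{i_l}(x)-c_l|<1$ for $1\le l\le k$.
\end{enumerate}
Thus a nonzero coordinate of a high level determines many coordinates of $q(x)$ with good precision.

The first ingredient, proved in Section~\ref{sec:hilbert}, is a variant of the Hilbert space maps of \cite{OAI1} and \cite{Tanaka}.

\begin{thmx}\label{thm:B}
For every $\varepsilon>0$ there is a localized map $q:U\oplus_2\ell_2\to U$ such that $h(u,v)=u+q(u,v)$ defines a bijection of $U\oplus_2\ell_2$ onto $U$, and both $h$ and $h^{-1}$ are $(1+\varepsilon)$-Lipschitz.
\end{thmx}

The second ingredient is the following lifting theorem.

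\begin{thmx}\label{thm:C}
Let $q:M\to U$ be a localized map and let $p,p_1,p_2$ be as in Theorem~\ref{thm:A}. There are a Banach space $Z$ satisfying $(a)$ and $(b)$ of that theorem, a bounded linear operator $Q:Z\to U$ and a Lipschitz map $F:M\to Z$ such that $Q\circ F=q$.
\end{thmx}

The lift $F$ replaces each number $q_i(x)$ by an integrable function of two real variables. The first variable records the value $q_i(x)$. The second records where the tails $\tau_j(x)$ become small. Integration over rectangles then provides enough localized functionals to prove $(b)$. At the same time, rectangles form a family simple enough for the method of Pisier and Xu \cite{PX} to give $(a)$. The required version of their theorem is proved in Section~\ref{sec:PX}. The space $Z$ is defined in Section~\ref{sec:space}, and its subspaces are studied in Section~\ref{sec:subspaces}.

The main result follows from these two theorems by the change of variables and the weighting of the norm introduced in \cite{OAI1}.

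\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $q$ and $h$ from Theorem~\ref{thm:B} with $\varepsilon/2$ in place of $\varepsilon$, and take $Z,Q,F$ from Theorem~\ref{thm:C}. Define
\[
 \Phi(z,v)=z+F(Qz,v),\qquad z\in Z,\ v\in\ell_2.
\]
Then $Q\Phi(z,v)=h(Qz,v)$. Hence the only possible preimage of $b\in Z$ is $(b-F(u,v),v)$, where $(u,v)=h^{-1}(Qb)$. It is indeed a preimage, because $Q(b-F(u,v))=h(u,v)-q(u,v)=u$. So $\Phi$ is a bijection.

For $\sigma>0$ give $Z$ the equivalent norm $(\norm{Qz}^2+\sigma^2\norm z_Z^2)^{1/2}$. This does not affect $(a)$ or $(b)$. Take two points $(z,v)$, $(z',v')$ and put $x=(Qz,v)$, $x'=(Qz',v')$. Their distance in $Z\oplus_2\ell_2$ is
\[
 d=\big(\norm{x-x'}^2+\sigma^2\norm{z-z'}_Z^2\big)^{1/2}.
\]
The distance of their images under $\Phi$ differs by at most $\sigma\Lip(F)d$ from
\[
 \big(\norm{h(x)-h(x')}^2+\sigma^2\norm{z-z'}_Z^2\big)^{1/2},
\]
where $\Lip(F)$ refers to the original norm. The last expression lies between $(1+\varepsilon/2)^{-1}d$ and $(1+\varepsilon/2)d$. Thus $(c)$ holds when $\sigma$ is small enough.
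\end{proof}

\begin{remark}
(1) Let $p\neq2$. The operator $Q$ is strictly singular by $(b)$, although $v\mapsto QF(0,v)=h(0,v)$ is a bi-Lipschitz embedding of $\ell_2$.

(2) For $p\ne2$ the space $Z$ necessarily fails the Radon--Nikod\'ym property, since otherwise differentiation would produce a copy of $\ell_2$ in it. We do not settle the Lipschitz isomorphism problem for separable reflexive spaces. A counterexample there would consist of two spaces each complemented in the other \cite{HM}, so it cannot be detected by the invariant used here.
\end{remark}

\section{Preliminaries}

We work with real Banach spaces and write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. The exponent conjugate to $p$ is $p'$. The symbols $\epsilon_n$ stand for independent uniformly distributed signs. The letter $C$ denotes a constant which may change from line to line and may depend on the fixed spaces and parameters, but not on the vectors or their number.

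For type, cotype and Kahane's inequalities see \cite{AK}. Type passes to subspaces and quotients. If $X$ has type $r$ and $r\le p<\infty$, then $\ell_p(X)$ has type $r$. If $X^*$ has type $r$, then $X$ has cotype $r'$. Every space has type $1$.

\subsection{Lipschitz maps and Lipschitz-free spaces}

Let $M$ and $X$ be Banach spaces. A Lipschitz map $F:M\to X$ with $F(0)=0$ has a linearization $\widetilde F:\F(M)\to X$ of norm $\Lip(F)$, where $\F(M)$ is the Lipschitz-free space over $M$; see \cite{GK}. Equip $X_F=\widetilde F(\F(M))$ with the quotient norm. It is a Banach space continuously included in $X$. The map $F:M\to X_F$ is $1$-Lipschitz, and its range spans a dense subspace. For every bounded linear operator $R$ defined on $X$,
\begin{equation}\label{eq:free}
 \norm{R|_{X_F}}=\Lip(R\circ F).
\end{equation}

\begin{fact}\label{fact:disjoint}
Let $g_1,\dots,g_N$ be $L$-Lipschitz real functions on a Banach space $M$. Suppose that $M_1,\dots,M_N\subset M$ are pairwise disjoint and that $g_n$ takes at most two values on $M\setminus M_n$. Then every sum $\sum_n\pm g_n$ is $L$-Lipschitz.
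\end{fact}

\begin{proof}
Restrict the functions to a segment. The derivative of a Lipschitz function of one variable vanishes almost everywhere on each level set. Hence, at almost every point of the segment, at most one of the $N$ derivatives is nonzero.
\end{proof}

\subsection{Real interpolation}

Our reference is \cite[Chapter~3]{BeL}. Let $(A_0,A_1)$ be a Banach couple, $0<\theta<1$ and $1<p<\infty$. We use the notation
\[
 K(t,x)=\inf\{\norm{x_0}_{A_0}+t\norm{x_1}_{A_1}:x=x_0+x_1\},
\]
and we norm $A=(A_0,A_1)_{\theta,p}$ by
\[
 \norm x_A=\Big(\sum_{n\in\Z}\big(2^{-n\theta}K(2^n,x)\big)^p\Big)^{1/p}.
\]
For $t>0$, $x\in A$ and $f\in(A_0+A_1)^*$ we have
\begin{equation}\label{eq:interp}
 K(t,x)\le Ct^\theta\norm x_A,\qquad
 \norm f_{A^*}\le C\norm f_{A_0^*}^{1-\theta}\norm f_{A_1^*}^\theta.
\end{equation}
By the equivalence theorem, $\norm x_A$ is equivalent to the infimum of $\max\{\alpha_0,\alpha_1\}$ over all representations $x=\sum_{n\in\Z}x_n$, convergent in $A_0+A_1$, where
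\begin{equation}\label{eq:J}
 \alpha_0=\big\|(2^{-n\theta}x_n)_n\big\|_{\ell_p(A_0)},\qquad
 \alpha_1=\big\|(2^{n(1-\theta)}x_n)_n\big\|_{\ell_p(A_1)}.
\end{equation}
The space $A_0\cap A_1$ is dense in $A$. If it is also dense in $A_0$ and $A_1$, then $A^*=(A_0^*,A_1^*)_{\theta,p'}$, with constants depending only on $\theta$ and $p$.

The next lemma is well known; see \cite{Beauzamy}. Assertion $(iv)$ goes back to L\'evy \cite{Levy}.

\begin{lemma}\label{lem:interp}
Let $A_0\subset A_1$ be a continuous inclusion of Banach spaces and let $A=(A_0,A_1)_{\theta,p}$. Let $r_0,r_1\in[1,2]$ and $1/r=(1-\theta)/r_0+\theta/r_1$.
\begin{enumerate}[$(i)$]
\item If $A_j$ has type $r_j\le p$ for $j=0,1$, then $A$ has type $r$.
\item If $A_j^*$ has type $r_j\le p'$ for $j=0,1$, then $A^*$ has type $r$.
\item If $A_1^*$ is separable, then so is $A^*$.
\item If the norms of $A$ and $A_1$ are not equivalent on a closed subspace $Y\subset A$, then $Y$ contains a copy of $\ell_p$.
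\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$: This part is valid for any couple. Shifting the index in \eqref{eq:J} multiplies $\alpha_0$ by $2^{l\theta}$ and $\alpha_1$ by $2^{-l(1-\theta)}$, where $l\in\Z$ is arbitrary. It follows that $\norm x_A\le C\alpha_0^{1-\theta}\alpha_1^\theta$ for every representation. It also follows that every $x$ has a representation with $\alpha_j\le C\norm x_A^{r/r_j}$ for $j=0,1$. Choose such representations for $x^1,\dots,x^N$ and add them with random signs. Since $\ell_p(A_j)$ has type $r_j$, H\"older's inequality gives
\[
 \E\Big\|\sum_l\epsilon_lx^l\Big\|_A\le C\Big(\sum_l\|x^l\|_A^r\Big)^{(1-\theta)/r_0+\theta/r_1}.
\]

$(ii)$, $(iii)$: Replacing $A_1$ by the closure of $A_0$ changes neither $A$ nor the hypotheses. Then $A^*=(A_0^*,A_1^*)_{\theta,p'}$, and $A_1^*$ is dense in this space. This proves $(iii)$, and $(ii)$ follows from $(i)$.

$(iv)$: The diagonal map embeds $A$ isometrically in the $\ell_p$-sum of the spaces $(A_1,2^{-n\theta}K(2^n,\cdot))$. There is a normalized sequence in $Y$ which tends to $0$ in $A_1$, and hence in each summand. By a gliding hump argument it has a subsequence equivalent to the unit vector basis of $\ell_p$.
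\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:hilbert}

Put $H=\ell_2(\Sigma)$, so that $U=\ell_2(\N;H)$, and put $M=U\oplus_2\ell_2$. For $u\in U$ we write $u_j\in H$ for its component at position $j$ and $u(i)\in\R$ for its coordinate at $i\in I$. We insert the coordinates of $v\in\ell_2$ along slowly moving unit vectors of $H$. Letting these vectors depend on both the point and its image allows us to obtain bijectivity from the contraction principle. The proof has four steps.

\smallskip
{\bf Step 1.} A family of isometries.
\smallskip

Let $e=(e_j)$ be a sequence of unit vectors in $H$. Define $A_e(u,v)=y$ by
\begin{equation}\label{eq:A}
 y_j=u_j+(a_j-\pair{u_j}{e_j})e_j,\qquad\text{where }a_{2l-1}=v_l,\quad a_{2l}=\pair{u_l}{e_l}.
\end{equation}
This is a linear isometry of $M$ onto $U$. Its inverse is given by
\begin{equation}\label{eq:Ainv}
 u_j=y_j+(\pair{y_{2j}}{e_{2j}}-\pair{y_j}{e_j})e_j,\qquad v_j=\pair{y_{2j-1}}{e_{2j-1}}.
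\end{equation}

\smallskip
{\bf Step 2.} The moving unit vectors.
\smallskip

Let $W=M\oplus_2U$. We write its points as $w=(x,y)$ with $x=(u,v)$. Define
\[
 m_j(w)=\big(\norm{u_j}^2+b_j^2+\norm{y_j}^2+\norm{y_{2j}}^2\big)^{1/2},\qquad\text{where }b_{2l-1}=|v_l|,\quad b_{2l}=\norm{u_l},
\]
and $\tau_j(w)=(\sum_{l\ge j}m_l(w)^2)^{1/2}$. These are seminorms and $\sum_jm_j(w)^2\le2\norm w^2$. Thus $m:W\to\ell_2$ and all the functions $\tau_j$ are $\sqrt2$-Lipschitz.

Fix $\delta\in(0,1)$. Define $(\rho_k)_{k\in\Z}$ by $\rho_0=\delta$ and
\[
 \log(\rho_k/\rho_{k+1})=d_k:=2^{|k|}\delta^{-2}.
\]
Then $\rho_k\le\delta\exp(-k)$ for $k\ge0$. Let $\lambda:(0,\infty)\to\R$ satisfy $\lambda(\rho_k)=k$ and be an affine function of the logarithm on each interval $[\rho_{k+1},\rho_k]$.

Define a curve $\gamma=(\gamma_n)_{n\in\Z}:\R\to\ell_2(\Z)$ by $\gamma_n(t)=\cos\frac{\pi(t-n)}2$ if $|t-n|<1$, and $\gamma_n(t)=0$ otherwise. It is $2$-Lipschitz and lies in the unit sphere. Put $\pi_l(w)=y(i_l)-u(i_l)$. For $k\ge1$ set
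\[
 \xi_k(w)=\gamma(k\pi_1(w))\otimes\dots\otimes\gamma(k\pi_k(w))\in\ell_2(\{k\}\times\Z^k)\subset H.
\]
For $k\le0$ let $\xi_k(w)=\xi_k$ be the only unit basis vector of level $k$. The vectors $\xi_k(w)$ have norm one, they lie in mutually orthogonal subspaces, and $\Lip(\xi_k)\le3(k^+)^2$. Finally, define unit vectors
\[
 e_j(w)=\sum_{k\in\Z}\gamma_k\big(\lambda(\tau_j(w))\big)\,\xi_k(w)\quad\text{if }\tau_j(w)>0,
\]
and $e_j(w)=\xi_0$ if $\tau_j(w)=0$.

\smallskip
{\bf Step 3.} Put $\Psi(w)=A_{e(w)}x$ and $\Theta(w)=A_{e(w)}^{-1}y$. There is an absolute constant $C_0$ such that, for all $w=(x,y)$ and $w'=(x',y')$,
\begin{equation}\label{eq:slow}
\begin{aligned}
 \norm{\Psi(w)-\Psi(w')}&\le\norm{x-x'}+C_0\delta\norm{w-w'},\\
 \norm{\Theta(w)-\Theta(w')}&\le\norm{y-y'}+C_0\delta\norm{w-w'}.
\end{aligned}
\end{equation}
\smallskip

The map $e_j$ is continuous wherever $\tau_j>0$. In \eqref{eq:A} and \eqref{eq:Ainv} it is only ever multiplied by, or paired with, a quantity of size at most $\sqrt2m_j$. Hence every component of $\Psi$ and of $\Theta$ is continuous on $W$. Since $\norm{\Psi(w)}=\norm x$ and $\norm{\Theta(w)}=\norm y$, both maps are norm continuous. We may therefore assume that $w$ and $w'$ have only finitely many nonzero components.

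Parametrize the segment from $w$ to $w'$ by arc length and denote derivatives by dots. On this segment each seminorm $\tau_j$ either vanishes identically or has at most one zero, and the former holds for all large $j$. So $\Psi$ and $\Theta$ are locally Lipschitz on the segment outside a finite set. Put
\[
 \Xi=\Big(\sum_jm_j^2\norm{\dot e_j}^2\Big)^{1/2}.
\]
Differentiation of \eqref{eq:A} gives $A_e\dot x$ and three further terms. Their components are $(a_j-\pair{u_j}{e_j})\dot e_j$ at position $j$, then $-\pair{u_j}{\dot e_j}e_j$ at position $j$, and $\pair{u_l}{\dot e_l}e_{2l}$ at position $2l$. Their norms are at most $\sqrt2\,\Xi$, $\Xi$ and $\Xi$. Formula \eqref{eq:Ainv} is treated in the same way. Thus, almost everywhere,
\[
 \|\dot\Psi\|\le\norm{\dot x}+4\Xi,\qquad\|\dot\Theta\|\le\norm{\dot y}+4\Xi.
\]

It remains to bound $\Xi$. At a given point of the segment, let $N_k=\{j:\rho_{k+1}<\tau_j\le\rho_k\}$. This is a finite interval of integers. At almost every point we have
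\[
 \norm{\dot e_j}\le\frac{2\sqrt2}{d_k\tau_j}+3\big((k+1)^+\big)^2\qquad\text{for all }k\in\Z,\ j\in N_k.
\]
Clearly $\sum_{j\in N_k}m_j^2\le\rho_k^2$. Further, $m_j^2/\tau_j^2=1-\tau_{j+1}^2/\tau_j^2$ is at most $1$ for the last element of $N_k$, and at most $2\log(\tau_j/\tau_{j+1})$ for the others. Hence $\sum_{j\in N_k}m_j^2/\tau_j^2\le1+2d_k\le3d_k$. Consequently,
\[
 \Xi\le\Big(\sum_{k\in\Z}\frac{24}{d_k}\Big)^{1/2}+\Big(\sum_{k\ge0}9(k+1)^4\rho_k^2\Big)^{1/2}\le\frac{C_0}4\,\delta
\]
for an absolute constant $C_0$. Integration along the segment yields \eqref{eq:slow}.

\smallskip
{\bf Step 4.} Conclusion.
\smallskip

Choose $\delta$ so that $C_0\delta<1$ and $(1+C_0\delta)/(1-C_0\delta)\le1+\varepsilon$. Consider the set
\[
 \{(x,y)\in W:y=\Psi(x,y)\}=\{(x,y)\in W:x=\Theta(x,y)\}.
\]
By \eqref{eq:slow}, all the maps $\Psi(x,\cdot)$ and $\Theta(\cdot,y)$ are strict contractions. So this set is the graph of a bijection $h:M\to U$, and $h(0)=0$. Applying \eqref{eq:slow} to two points of the graph shows that $h$ and $h^{-1}$ are $(1+\varepsilon)$-Lipschitz.

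Put $q(u,v)=h(u,v)-u$, and regard $m$ as a Lipschitz function of $x$ by substituting $w=(x,h(x))$. The component of $q(x)$ at position $j$ is $(a_j-\pair{u_j}{e_j})e_j$, which gives (L1). Suppose that $q_i(x)\ne0$ for $i=(j,k,c)$. Then $\tau_j(w)>0$ and the coordinate $(k,c)$ of $e_j(w)$ is nonzero. Hence $|\lambda(\tau_j(w))-k|<1$, and $|k\pi_l(w)-c_l|<1$ for $1\le l\le k$. Since $\pi_l(w)=q_{i_l}(x)$, we obtain (L2) and (L3). This proves Theorem~\ref{thm:B}.

\section{Vector-valued spaces of Pisier and Xu}\label{sec:PX}

Let $B$ be a Banach space. For $g\in L_1(\R;B)$ put
\[
 \norm g_*=\sup\Big\{\Big\|\int_\Delta g\Big\|:\Delta\subset\R\text{ an interval}\Big\}\le\norm g_1.
\]
Let $V(B)$ be the completion of $L_1(\R;B)$ in this norm, and set
\[
 P(B)=(L_1(\R;B),V(B))_{1/2,2}.
\]
Since $\norm g_*\le K(1,g)$, integration over any interval defines a contraction $P(B)\to B$.

For $B=\R$ the next proposition is a theorem of Pisier and Xu \cite{PX}. Their spaces, and their use in obtaining spaces of nontrivial type without the Radon--Nikod\'ym property, are also discussed in \cite{Pisier}. We need to apply the construction twice, so we prove the vector-valued statement.

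\begin{proposition}\label{prop:PX}
If $B$ and $B^*$ have type $r$ for every $r<2$, then so do $P(B)$ and $P(B)^*$.
\end{proposition}

\begin{proof}
Fix $1<r<2$ and put $\kappa=1/r-1/2\in(0,1/2)$. The first two steps use only the hypothesis on $B$.

\smallskip
{\bf Step 1.} Let $\theta=1/2\pm\kappa$, let $g_1,\dots,g_N\in L_1(\R;B)$ and put $a_n=\norm{g_n}_1^{1-\theta}\norm{g_n}_*^\theta$. Then $X=\sum_n\epsilon_ng_n$ satisfies
\begin{equation}\label{eq:weak}
 \big(\E K(t,X)^2\big)^{1/2}\le Ct^\theta\Big(\sum_na_n^r\Big)^{1/r},\qquad t>0.
\end{equation}
\smallskip

We may assume that all $g_n$ are nonzero and that $\sum_na_n^r=1$. Consider the probability densities $w_n=\norm{g_n(\cdot)}/\norm{g_n}_1$ and $w=\sum_na_n^rw_n$, and use the same letters for the corresponding measures. For each interval $\Delta$ we have $\|\int_\Delta g_n\|\le a_nw_n(\Delta)^{1-\theta}$. Fix $\sigma\ge2$ with $1/\sigma<1-\theta$. The type of $B$, Kahane's inequality and Jensen's inequality (note that $r(1-\theta)\le1$) give
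\begin{equation}\label{eq:increment}
 \Big(\E\Big\|\int_\Delta X\Big\|^\sigma\Big)^{1/\sigma}
 \le C\Big(\sum_na_n^rw_n(\Delta)^{r(1-\theta)}\Big)^{1/r}\le Cw(\Delta)^{1-\theta}.
\end{equation}

Choose nested partitions $\mathcal P_l$, $l\ge0$, of $\R$ into $2^l$ intervals of $w$-measure $2^{-l}$. Put $X_{-1}=0$ and
\[
 X_l=\sum_{\Delta\in\mathcal P_l}2^l\Big(\int_\Delta X\Big)w\one_\Delta,\qquad
 \beta_l=\Big(\sum_{\Delta\in\mathcal P_l}\Big\|\int_\Delta X\Big\|^\sigma\Big)^{1/\sigma}.
\]
The function $X-X_l$ has integral zero over each member of $\mathcal P_l$, and its norm is pointwise bounded by a multiple of $w$ independent of $l$. Hence $X_l\to X$ in $V(B)$.

For $l\ge1$, the difference $X_l-X_{l-1}$ is a sum of pieces of mean zero, one supported on each member of $\mathcal P_{l-1}$. If $\Delta',\Delta''$ are the halves of that member, the piece has $L_1$-norm at most $\|\int_{\Delta'}X\|+\|\int_{\Delta''}X\|$. The $*$-norm of any sum of these pieces is at most twice the largest of their $L_1$-norms. We estimate the $\lfloor t\rfloor$ largest pieces (all of them, if there are fewer) in $L_1$ and the others in $V(B)$. H\"older's inequality then gives
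\[
 K(t,X_l-X_{l-1})\le C\min\{t,2^l\}^{1-1/\sigma}\beta_l.
\]
This also holds for $l=0$. By \eqref{eq:increment}, $(\E\beta_l^\sigma)^{1/\sigma}\le C2^{l(1/\sigma-1+\theta)}$. Therefore
\[
 \big(\E K(t,X)^2\big)^{1/2}\le C\sum_{l\ge0}\min\{t,2^l\}^{1-1/\sigma}\,2^{l(1/\sigma-1+\theta)}\le Ct^\theta,
\]
because $0<\theta<1-1/\sigma$.

\smallskip
{\bf Step 2.} $P(B)$ has type $r$.
\smallskip

Let $g_1,\dots,g_N\in P(B)$. By \eqref{eq:J} we can write $g_n=\sum_{l\in\Z}g_{n,l}$ so that the numbers
\[
 b_{n,l}=\max\{2^{-l/2}\norm{g_{n,l}}_1,\,2^{l/2}\norm{g_{n,l}}_*\}
\]
satisfy $\sum_lb_{n,l}^2\le C\norm{g_n}_{P(B)}^2$. Put $b_l=(\sum_nb_{n,l}^r)^{1/r}$. We have $\norm{g_{n,l}}_1^{1-\theta}\norm{g_{n,l}}_*^\theta\le2^{l(1/2-\theta)}b_{n,l}$. Using \eqref{eq:weak} with the better of the two values of $\theta$, we get
\[
 2^{-k/2}\Big(\E K\Big(2^k,\sum_n\epsilon_ng_{n,l}\Big)^2\Big)^{1/2}\le C2^{-\kappa|k-l|}b_l,\qquad k,l\in\Z.
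\]
Sum over $l$ and take the $\ell_2$-norm in $k$. The inequalities of Young and Minkowski yield
\[
 \Big(\E\Big\|\sum_n\epsilon_ng_n\Big\|_{P(B)}^2\Big)^{1/2}\le C\Big(\sum_lb_l^2\Big)^{1/2}\le C\Big(\sum_n\norm{g_n}_{P(B)}^r\Big)^{1/r}.
\]

\smallskip
{\bf Step 3.} $P(B)^*$ has type $r$.
\smallskip

Let $P_n(B)\subset P(B)$ consist of the functions which vanish off $[-n,n)$ and are constant on dyadic intervals of length $2^{-n}$. These subspaces increase and their union is dense. It suffices to bound the type $r$ constants of their duals uniformly.

The averaging projection onto $P_n(B)$ is contractive for $\norm\cdot_1$. It is also contractive for $\norm\cdot_*$, since $\norm g_*$ is the diameter of the range of a primitive of $g$. Hence $P_n(B)=(\ell_1^d(B),s^d(B))_{1/2,2}$, where $d=n2^{n+1}$ and $s^d(B)$ is $B^d$ with the norm $\max_{a\le b}\|\sum_{l=a}^bx_l\|$.

For $f=(f_l)\in(B^*)^d$ put $f_{d+1}=0$ and $\partial f=(f_l-f_{l+1})_{l\le d}$. Summation by parts shows that the norm of $f$ in $s^d(B)^*$ is equivalent to that of $\partial f$ in $\ell_1^d(B^*)$. The norm of $f$ in $\ell_1^d(B)^*=\ell_\infty^d(B^*)$ is equivalent to that of $\partial f$ in $s^d(B^*)$. Both equivalences hold with constant $2$. By the duality theorem, $\partial$ is an isomorphism of $P_n(B)^*$ onto
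\[
 (s^d(B^*),\ell_1^d(B^*))_{1/2,2}=P_n(B^*)\subset P(B^*),
\]
with constants independent of $n$. Now apply Step 2 to $B^*$.
\end{proof}

Let $\mathcal D$ consist of $\R$ and all dyadic intervals $[a2^{-l},(a+1)2^{-l})$ with $a\in\Z$ and $l\in\N_0$. Put $\Lambda_0=[0,1)$ and $\Lambda_s=[s,\infty)$ for $s\in\N$, and let $T=\mathcal D\times\N_0$. For $g\in L_1(\R^2)$ define
\[
 (Sg)(\Delta,s)=\int_{\Delta\times\Lambda_s}g,\qquad(\Delta,s)\in T.
\]
Then $S$ is a contraction from $L_1(\R^2)$ into $c_0(T)$, as one sees by first considering bounded functions of bounded support.

\begin{corollary}\label{cor:PX}
There is a Banach space $A$, continuously included in $c_0(T)$, such that $S$ maps $L_1(\R^2)$ boundedly into $A$, and both $A$ and $A^*$ have type $r$ for every $r<2$.
\end{corollary}

\begin{proof}
The natural map $L_1(\R^2)=L_1(\R;L_1(\R))\to P(P(\R))$ is bounded. Let $X$ be the closure of its range. Integration over any rectangle is a functional of norm at most one on $X$, so $S$ extends to a contraction $X\to c_0(T)$. Let $A$ be its range with the quotient norm. Then $A$ is a quotient of a subspace of $P(P(\R))$, and $A^*$ is a subspace of a quotient of $P(P(\R))^*$. Apply Proposition~\ref{prop:PX} twice.
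\end{proof}

\section{Construction of the space and of the lift}\label{sec:space}

From now on $q:M\to U$ is a localized map, with associated $(\rho_k)$, $m$ and $(\tau_j)$, and $L\ge1$ is a Lipschitz constant for $q$. By (L1) and (L2),
\begin{equation}\label{eq:level}
 \Big(\sum_{k(i)=k}q_i(x)^2\Big)^{1/2}\le2\rho_{k-1},\qquad x\in M,\ k\in\Z.
\end{equation}
In particular, each $q_i$ is bounded. By (L3) it follows that, among the indices of a given position and level, only finitely many have $q_i\not\equiv0$.

\subsection{The lift}

For $k\in\Z$ and $s\in\N$ put
\[
 \psi_{k,s}(x)=\min\{1,\tau_s(x)^2/\rho_{k+1}^2\},\qquad
 \mu_k(x)=\sum_{s\in\N}\big(\psi_{k,s}(x)-\psi_{k,s+1}(x)\big)\one_{[s,s+1)}.
\]
The numbers $\psi_{k,s}(x)$ decrease to $0$ as $s\to\infty$. Hence $\mu_k(x)\ge0$, and its integral over $\Lambda_s$ equals $\psi_{k,s}(x)\le1$ for $s\in\N$.

\begin{lemma}\label{lem:mu}
Each map $\mu_k:M\to L_1(\R)$ is Lipschitz.
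\end{lemma}

\begin{proof}
Put $\rho=\rho_{k+1}$ and regard $\psi_s=\psi_{k,s}$ as a function of $a=m(x)\in\ell_2$. Let $a$ move along a line with velocity $b$. At all but countably many points, all the functions $\psi_s$ are differentiable. At such a point let $s_0$ be the first index with $\psi_{s_0}<1$. Then $\dot\psi_s=0$ for $s<s_0$, and $\dot\psi_s=2\rho^{-2}\sum_{l\ge s}a_lb_l$ for $s\ge s_0$. Thus
\[
 \sum_s|\dot\psi_s-\dot\psi_{s+1}|\le4\rho^{-2}\sum_{l\ge s_0}|a_lb_l|\le4\rho^{-1}\norm b.
\]
Integration gives $\Lip(\mu_k)\le4\rho^{-1}\Lip(m)$.
\end{proof}

Put $\iota(t)=\one_{[0,t]}$ for $t\ge0$ and $\iota(t)=-\one_{[t,0]}$ for $t<0$. Then $\iota:\R\to L_1(\R)$ is an isometry. By \eqref{eq:level} and Lemma~\ref{lem:mu}, the map
\[
 x\mapsto\big(\iota(q_i(x))\otimes\mu_k(x)\big)_{k(i)=k}\in\ell_2(I;L_1(\R^2))
\]
is Lipschitz with constant at most $L_k=L+2\rho_{k-1}\Lip(\mu_k)$. Put $\omega_k=2^{-|k|}/L_k\le1$. With $A$ as in Corollary~\ref{cor:PX}, set
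\[
 G_0=\ell_2(I;A)\subset D=\ell_2(I;c_0(T)),
\]
and define
\[
 F(x)=\Big(S\big[\iota(q_i(x))\otimes\big(\one_{[0,1)}+\omega_{k(i)}\mu_{k(i)}(x)\big)\big]\Big)_{i\in I}.
\]
Then $F:M\to G_0$ is Lipschitz and $F(0)=0$.

We view elements of $D$ as real functions on $I\times T$. For a Borel set $\Delta\subset\R$ put $\varphi_\Delta(t)=\int_0^t\one_\Delta$. In coordinates,
\begin{equation}\label{eq:F}
 F(x)(i,\Delta,s)=
 \begin{cases}
  \varphi_\Delta(q_i(x)),&s=0,\\
  \omega_{k(i)}\,\psi_{k(i),s}(x)\,\varphi_\Delta(q_i(x)),&s\ge1.
 \end{cases}
\end{equation}
The formula $Qy=(y(i,\R,0))_{i\in I}$ defines a contraction $Q:D\to U$, and $Q\circ F=q$.

\subsection{The space}

Let $Z_0=\widetilde F(\F(M))\subset G_0$ carry the quotient norm. Choose $\theta\in(0,1)$, and then $r$ with
\begin{equation}\label{eq:r}
 1+\theta<r<2.
\end{equation}
The spaces $G_0$ and $G_0^*$ have every type smaller than $2$. By Lemma~\ref{lem:interp}, for a sufficiently small $\eta\in(0,1)$ the space
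\[
 G=(G_0,D)_{\eta,2}
\]
and its dual both have type $r$. Finally, put
\[
 Z=(Z_0,G)_{\theta,p}.
\]
The inclusions $Z_0\subset Z\subset G\subset D$ are continuous. Hence $F:M\to Z$ is Lipschitz and $Q:Z\to U$ is bounded. Moreover, $F(M)$ spans a dense subspace of $Z$.

Since $D^*$ is separable, two applications of Lemma~\ref{lem:interp}$(iii)$ show that $Z^*$ is separable. By the same lemma, $Z$ has type $a$ and $Z^*$ has type $b$, where
\[
 \frac1a=1-\theta+\frac\theta{\min\{p,r\}},\qquad\frac1b=1-\theta+\frac\theta{\min\{p',r\}}.
\]
As $\theta\to1$, condition \eqref{eq:r} forces $r\to2$, so $a\to\min\{p,2\}$ and $b'\to\max\{p,2\}$. We fix $\theta$ so that $a\ge p_1$ and $b'\le p_2$. Then $Z$ has property $(a)$ of Theorem~\ref{thm:A}.

We record two properties of bounded subsets of $Z$. By \eqref{eq:interp}, for $y\in B_Z$ and $t>0$ we can write
\begin{equation}\label{eq:split}
 y=y'+y'',\qquad\norm{y'}_{Z_0}\le Ct^\theta,\qquad\norm{y''}_G\le Ct^{\theta-1}.
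\end{equation}

\begin{lemma}\label{lem:bounded}
\begin{enumerate}[$(i)$]
\item For every $\beta>0$ there is $\lambda>0$ with $B_Z\subset\lambda B_{Z_0}+\beta B_D$.
\item A bounded sequence in $Z$ which tends to $0$ in $D$ tends to $0$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion $(i)$ follows from \eqref{eq:split} with $t$ large. For $(ii)$, let $K$ refer to the couple $(G_0,D)$. We use \eqref{eq:split} with $t^\eta$ in place of $t$, and then \eqref{eq:interp}. For $y\in B_Z$ this gives
\[
 K(t,y)\le C\norm{y'}_{Z_0}+Ct^\eta\norm{y''}_G\le Ct^{\theta\eta}.
\]
Also $K(t,y)\le t\norm y_D$. Now apply dominated convergence to the series $\norm y_G^2=\sum_{n\in\Z}(2^{-n\eta}K(2^n,y))^2$.
\end{proof}

\section{Subspaces of $Z$ and completion of the proof}\label{sec:subspaces}

By Lemma~\ref{lem:interp}$(iv)$, property $(b)$ is a consequence of the following proposition, which therefore completes the proof of Theorem~\ref{thm:C}. Obtaining saturated spaces by interpolation with a thin convex set is an idea of Neidinger \cite{Neidinger}, developed further by Argyros and Felouzis \cite{AF}. The proposition supplies the thinness needed in our situation.

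\begin{proposition}\label{prop:thin}
If the norms of $Z$ and $G$ are equivalent on a closed subspace $Y\subset Z$, then $Y$ is finite-dimensional.
\end{proposition}

\begin{proof}
We shall show that $B_Y$ is relatively compact in $D$. We begin with some notation.

For $\mathcal S\subset I\times T$ put
\[
 [\mathcal S]=\sup_{y\in B_Y}\norm{\one_{\mathcal S}\,y}_D.
\]
This set function is monotone and subadditive. We describe sets of triples $(i,\Delta,s)$ by the conditions defining them. If $[\mathcal S]>\beta>0$, then there are $y\in B_Y$, a finite set $E\subset I$, triples $(i,\Delta_i,s_i)\in\mathcal S$ for $i\in E$, and a unit vector $b\in\ell_2(E)$ such that the functional
\begin{equation}\label{eq:test}
 f(z)=\sum_{i\in E}b_i\,z(i,\Delta_i,s_i),\qquad z\in D,
\end{equation}
satisfies $f(y)>\beta$. We take $b$ to be a positive multiple of $(y(i,\Delta_i,s_i))_{i\in E}$. We call $f$ a \emph{test functional} based on $E$. It has norm at most one. By \eqref{eq:F}, the function $f\circ F$ vanishes outside
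\[
 O(E)=\{x\in M:q_i(x)\ne0\text{ for some }i\in E\}.
\]

For $t\in\R$ and $l\in\N$, let $N_l(t)$ be the union of the dyadic interval of length $2^{-l}$ containing $t$ and its two neighbours. This is a neighbourhood of $t$. If $\Delta\in\mathcal D$ has length at least $2^{-l}$, then $\Delta\setminus N_l(t)$ arises from $\Delta$ by removing at most three dyadic subintervals of length $2^{-l}$. For $z\in D$ we define $z(i,\Delta\setminus N_l(t),s)$ by subtracting the corresponding coordinates from $z(i,\Delta,s)$. Formula \eqref{eq:F} remains valid for such sets. Since $z(i,\cdot)\in c_0(T)$,
\begin{equation}\label{eq:puncture}
 \lim_{l\to\infty}z(i,\Delta\setminus N_l(t),s)=z(i,\Delta,s).
\end{equation}

Finally, call a bounded sequence $(f_n)$ in $D^*$ \emph{tame} if the Lipschitz constants of the functions $\sum_{n\le N}\pm f_n\circ F$ are bounded independently of $N$ and of the signs.

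\smallskip
{\bf Step 1.} If $(f_n)$ is tame and $y_n\in B_Y$, then $\inf_nf_n(y_n)\le0$.
\smallskip

Suppose that $f_n(y_n)\ge\beta>0$ for all $n$. By \eqref{eq:free}, the sums $\sum_{n\le N}\epsilon_nf_n$ are uniformly bounded in $Z_0^*$. We use \eqref{eq:interp}, the equivalence of the two norms on $Y$, and the type $r$ of $G$ and $G^*$, to get
\[
\begin{aligned}
 \beta N&\le\E\Big\langle\sum_{n\le N}\epsilon_nf_n,\sum_{n\le N}\epsilon_ny_n\Big\rangle\\
 &\le C\,\E\Big(\Big\|\sum_{n\le N}\epsilon_nf_n\Big\|_{G^*}^\theta\Big\|\sum_{n\le N}\epsilon_ny_n\Big\|_G\Big)\le CN^{(1+\theta)/r}.
\end{aligned}
\]
For large $N$ this contradicts \eqref{eq:r}.

\smallskip
{\bf Step 2.} $[\,s\ge1,\ |k(i)|\ge n\,]\to0$ as $n\to\infty$.
\smallskip

Let $R_n$ be the coordinate projection of $D$ onto this set. It is a contraction. By \eqref{eq:free} and the choice of $\omega_k$, its norm as an operator from $Z_0$ to $D$ is at most $\sum_{|k|\ge n}2^{-|k|}$. Now use Lemma~\ref{lem:bounded}$(i)$.

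\smallskip
{\bf Step 3.} $[\,s=0,\ k(i)\le-n\,]\to0$ as $n\to\infty$.
\smallskip

Observe first that
\begin{equation}\label{eq:incompatible}
 j(i')\ge j(i)\ \text{ and }\ k(i')\le k(i)-2\quad\Longrightarrow\quad q_iq_{i'}\equiv0.
\end{equation}
Indeed, at a point where both functions are nonzero, (L2) would give
\[
 \rho_{k(i')+1}<\tau_{j(i')}\le\tau_{j(i)}<\rho_{k(i)-1}\le\rho_{k(i')+1}.
\]

Fix $j$, and suppose that $[\,s=0,\ j(i)=j,\ k(i)\le-n\,]>\beta>0$ for all $n$. We can then choose inductively $y_n\in B_Y$ and test functionals $f_n$ based on sets $E_n$ such that $f_n(y_n)>\beta$, and such that the hypothesis of \eqref{eq:incompatible} holds whenever $i\in E_n$, $i'\in E_{n'}$ and $n<n'$. The sets $O(E_n)$ are pairwise disjoint, so $(f_n)$ is tame by Fact~\ref{fact:disjoint}. This contradicts Step 1.

Thus the contribution of each fixed position tends to $0$. If the assertion of this step failed, there would consequently be $\beta>0$ such that $[\,s=0,\ j(i)\ge j,\ k(i)\le-n\,]>\beta$ for all $j$ and $n$. The same inductive choice would then be possible, with the same contradiction.

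\smallskip
{\bf Step 4.} $[\,s=0,\ k(i)\ge n\,]\to0$ as $n\to\infty$.
\smallskip

Suppose that all these numbers exceed some $\beta>0$. Choose $\lambda$ with $B_Z\subset\lambda B_{Z_0}+\frac\beta2B_D$.

We first concentrate the test functionals on indices which are nonzero at a single point. Fix $n$, and take $y$ and $f$ as in \eqref{eq:test} for the set $\{s=0,\ k(i)\ge n\}$. By \eqref{eq:free}, $\Lip(f\circ F)>\beta/(2\lambda)$. Put $E(x)=\{i\in E:q_i(x)\neq0\}$. Each $\varphi_{\Delta_i}$ is $1$-Lipschitz, so
\[
 |f(F(x))-f(F(x'))|\le\big(\|b\one_{E(x)}\|+\|b\one_{E(x')}\|\big)L\norm{x-x'}.
\]
Hence $\|b\one_{E(x)}\|>\beta/(4\lambda L)$ for some $x\in M$. Since $y(i,\Delta_i,0)=f(y)b_i$ for $i\in E$, it follows that
\[
 \sum_{i\in E(x)}b_i\,y(i,\Delta_i,0)>\beta':=\beta^3/(4\lambda L)^2.
\]

We have thus found, for each $n$, points $x_n\in M$ and $y_n\in B_Y$, a finite set $E_n$ of indices of level at least $n$, intervals $\Delta_{n,i}\in\mathcal D$, and a vector $(b_{n,i})_{i\in E_n}$ of norm at most one, such that
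\[
 q_i(x_n)\neq0\ \text{ for }i\in E_n,\qquad\sum_{i\in E_n}b_{n,i}\,y_n(i,\Delta_{n,i},0)>\beta'.
\]
Each $q_i$ is bounded. Passing to a subsequence, we may assume that $q_i(x_n)\to t_i$ for every $i\in I$. If $x\in O(E_n)$, then some coordinate of level at least $n$ is nonzero at both $x$ and $x_n$. By (L3), $|q_{i_l}(x)-q_{i_l}(x_n)|<2/n$ for $l\le n$. Therefore
\begin{equation}\label{eq:shrink}
 \lim_{n\to\infty}\ \sup_{x\in O(E_n)}|q_i(x)-t_i|=0\qquad\text{for every }i\in I.
\end{equation}

By \eqref{eq:puncture} we can choose $l_n$ so large that the functional
\[
 f_n(z)=\sum_{i\in E_n}b_{n,i}\,z\big(i,\Delta_{n,i}\setminus N_{l_n}(t_i),0\big)
\]
is defined and satisfies $f_n(y_n)>\beta'$. Its norm is at most $4$. The function $f_n\circ F$ vanishes outside $O(E_n)$, and it is constant on the set
\[
 \{x\in M:q_i(x)\in N_{l_n}(t_i)\text{ for all }i\in E_n\}.
\]
By \eqref{eq:shrink}, this set contains $O(E_{n'})$ for all large $n'$. After passing to a further subsequence, it contains $O(E_{n'})$ for all $n'>n$. Fact~\ref{fact:disjoint} now applies with
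\[
 M_n=O(E_n)\setminus\bigcup_{n'>n}O(E_{n'}).
\]
So $(f_n)$ is tame, contrary to Step 1.

\smallskip
{\bf Step 5.} For fixed $k\in\Z$, both $[\,k(i)=k,\ s\ge n\,]$ and $[\,k(i)=k,\ j(i)\ge n\,]$ tend to $0$ as $n\to\infty$.
\smallskip

Suppose that the first quantity exceeds some $\beta>0$ for all $n$. We construct integers $1=a_1<a_2<\cdots$ as follows. Given $a_n$, take $y_n\in B_Y$ and a test functional based on a set $E_n$, with data $b_{n,i},\Delta_{n,i},s_{n,i}$, for the set $\{k(i)=k,\ s\ge a_n\}$. Since $y_n(i,\cdot)\in c_0(T)$, we can choose $a_{n+1}>\max_is_{n,i}$ so large that
\[
 f_n(z)=\sum_{i\in E_n}b_{n,i}\big(z(i,\Delta_{n,i},s_{n,i})-z(i,\Delta_{n,i},a_{n+1})\big)
\]
still satisfies $f_n(y_n)>\beta$. We have $\norm{f_n}\le2$ and, by \eqref{eq:F},
\[
 f_n\circ F=\omega_k\sum_{a_n\le s<a_{n+1}}(\psi_{k,s}-\psi_{k,s+1})\,g_s,\qquad
 g_s=\sum_{i\in E_n,\ s_{n,i}\le s}b_{n,i}\,\varphi_{\Delta_{n,i}}\circ q_i.
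\]
Each $g_s$ is $L$-Lipschitz, and $|g_s|\le2\rho_{k-1}$ by \eqref{eq:level}. Different functionals involve disjoint ranges of $s$. The weights $\psi_{k,s}-\psi_{k,s+1}$ are nonnegative and have sum at most one. Hence
\[
 \Lip\Big(\sum_{n\le N}\pm f_n\circ F\Big)\le\omega_k\big(L+2\rho_{k-1}\Lip(\mu_k)\big)\le1.
\]
Thus $(f_n)$ is tame, contrary to Step 1.

For the second quantity, let $k(i)=k$ and $1\le s\le j(i)$. By (L2), $\psi_{k,s}=1$ wherever $q_i\ne0$. So the identity $z(i,\Delta,s)=\omega_kz(i,\Delta,0)$ holds on $F(M)$, and therefore on $Z$. If $j(i)\ge n$, it follows that $|z(i,\Delta,s)|\le\omega_k^{-1}|z(i,\Delta,n)|$ for $0\le s<n$. Consequently,
\[
 [\,k(i)=k,\ j(i)\ge n\,]\le\omega_k^{-1}[\,k(i)=k,\ s\ge n\,].
\]

\smallskip
{\bf Step 6.} For fixed $i\in I$ and $s\in\N_0$, we have $[\{(i,\Delta,s):|\Delta|\le2^{-n}\}]\to0$ as $n\to\infty$.
\smallskip

Otherwise there are $\beta>0$, $y_n\in B_Y$ and $\Delta_n\in\mathcal D$ with $|\Delta_n|\to0$ and $y_n(i,\Delta_n,s)>\beta$. By \eqref{eq:level} and \eqref{eq:F}, the coordinate $(i,\Delta,s)$ vanishes on $Z$ unless $\Delta$ meets $[-2\rho_{k(i)-1},2\rho_{k(i)-1}]$. We may therefore assume that the intervals $\Delta_n$ converge to a point $t$.

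Using \eqref{eq:puncture}, choose $\Delta_n'=\Delta_n\setminus N_{l_n}(t)$ with $y_n(i,\Delta_n',s)>\beta$. Each $\Delta_n'$ has positive distance from $t$. After passing to a subsequence, these sets are pairwise disjoint. Then every sum $\sum_{n\le N}\pm\varphi_{\Delta_n'}$ is $1$-Lipschitz and vanishes at $0$. The function $q_i$ is bounded and Lipschitz, and so is $\psi_{k(i),s}$ when $s\ge1$. By \eqref{eq:F}, the functionals $z\mapsto z(i,\Delta_n',s)$ form a tame sequence. This again contradicts Step 1.

\smallskip
{\bf Step 7.} Conclusion.
\smallskip

Fix $\beta>0$. We discard from $I\times T$ finitely many sets $\mathcal S$ for which the numbers $[\mathcal S]$ add up to less than $\beta$. By Steps 2--4, we can arrange that only finitely many levels remain. By Step 5, we can then arrange that only finitely many positions and values of $s$ remain. As noted after \eqref{eq:level}, only finitely many of the remaining indices $i$ have $q_i\not\equiv0$, and the coordinates belonging to the other indices vanish on $Z$. For each of the finitely many relevant pairs $(i,s)$, Step 6 removes the short intervals. Among the other members of $\mathcal D$, only finitely many meet $[-2\rho_{k(i)-1},2\rho_{k(i)-1}]$.

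Thus every element of $B_Y$ is within $\beta$, in the norm of $D$, of its restriction to one fixed finite set of coordinates. So $B_Y$ is relatively compact in $D$. By Lemma~\ref{lem:bounded}$(ii)$, a sequence in $B_Y$ which is Cauchy in $D$ is Cauchy in $G$, and hence in $Y$. Therefore $B_Y$ is compact and $Y$ is finite-dimensional.
\end{proof}

\end{document}
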